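\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mdframed,xcolor,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\cl}{cl}

\title{Conflict-Free Matching and Acyclic Edge Coloring\\ Can Be Done Online}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conflict-free matching theorem of Delcourt and Postle (2022) is a common
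generalization of the nibble theorems for hypergraph matchings and for
colorings of sparse hypergraphs. It finds an asymptotically optimal matching
that avoids a prescribed family of forbidden submatchings. In the
\emph{online} setting, guarantees of this precision were known for edge
coloring (BSVW STOC'24, FOCS'25), where every constraint involves two
decisions. We prove that the conflict-free matching theorem holds online, with
the same degree and codegree hypotheses, for every arrival order fixed in
advance, provided that the degree is at least polylogarithmic in the size of
the instance. Some such proviso is necessary. Our method also handles
conflicts of unbounded size. In particular, an $n$-vertex graph of maximum
degree $\Delta\ge(\log n)^{C}$ can be edge colored online, even from lists,
with $\Delta+O(\Delta/\log\Delta)$ colors and no two-colored cycle.
\end{abstract}

\section{Introduction}

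A matching in a hypergraph is \emph{conflict-free} if it contains no member of
a given family of forbidden submatchings, called \emph{conflicts}. Conflicts
express requirements that disjointness alone cannot, such as high girth in a
design. Delcourt and Postle \cite{DP}, and independently Glock, Joos, Kim,
K\"uhn and Lichev \cite{GJKKL}, discovered that sparse families of conflicts
can be avoided at asymptotically no cost. The hypotheses of \cite{DP} are as
follows.

\begin{definition}\label{def:sparse}
Let $G$ be a hypergraph whose edges have size at most $r$ (parallel edges are
allowed). Let $H$ be a family of matchings of $G$, each with between $2$ and
$g$ edges. The pair $(G,H)$ is \emph{$(D,\delta,\theta)$-sparse} if:
\begin{enumerate}[label=(S\arabic*),nosep]
\item any two vertices lie in at most $D^{1-\delta}$ common edges;
\item every edge lies in at most $\theta D^{j-1}\ln D$ conflicts of size $j$,
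for each $j$;
\item every set of $i$ edges lies in at most $D^{j-i-\delta}$ conflicts of
size $j$, for $2\le i<j$;
\item in the graph formed by the conflicts of size two, any two edges of $G$
have at most $D^{1-\delta}$ common neighbors, and an edge $f$ has at most
$D^{1-\delta}$ neighbors that contain a given vertex $v\notin f$.
\end{enumerate}
\end{definition}

Suppose that the vertices of $G$ are split into classes $A$ and $B$, that each
edge has exactly one vertex in $A$, and that the degrees in $A$ slightly
exceed the degrees in $B$. Then sparsity guarantees a conflict-free matching
that covers $A$ \cite[Theorem 1.16]{DP}. The proofs in \cite{DP,GJKKL} need
the whole instance at the outset, since they decide at random which part of it
to handle next. An \emph{online} algorithm has no such freedom. It sees the
vertices of $A$ in an order chosen by an adversary, and must match each one
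irrevocably before seeing the next.

Even without conflicts this is a serious restriction. Edge coloring is a
special case, and the conjecture of Bar-Noy, Motwani and Naor \cite{BMN} that
$(1+o(1))\Delta$ colors suffice online for large $\Delta$ stood for thirty
years before Blikstad, Svensson, Vintan and Wajc \cite{BSVW24} proved it. That
result concerns constraints on two decisions at a time. We have not seen the
following question stated in print, but it is the natural next one.

\begin{question}\label{q}
Does the conflict-free matching theorem hold online?
\end{question}

\paragraph{Our Main Result.} We answer Question~\ref{q} affirmatively.

\begin{theorem}\label{thm:main}
For all integers $r,g\ge2$ and all $\delta\in(0,1)$ there are $\theta,C>0$
with the following property. Let $(G,H)$ be $(D,\delta,\theta)$-sparse, with
vertex classes $A,B$ as above. Suppose that the degrees are at least
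$(1+D^{-\theta})D$ in $A$ and at most $D$ in $B$, that $G$ has at most $N\ge3$
vertices and edges altogether, and that $D\ge(\ln N)^C$. The vertices of $A$
arrive in an order fixed in advance. Each arrives with its edges, and each
conflict is revealed with its last edge. Then a randomized online algorithm
finds a conflict-free matching that covers $A$, with probability at least
$1-N^{-5}$.
\end{theorem}

The only hypothesis added to those of \cite{DP} is $D\ge(\ln N)^C$. It is
necessary up to the value of $C$, because randomized online edge coloring
requires $2\Delta-1$ colors when $\Delta=O(\sqrt{\log n})$ \cite{BMN}.

We derive Theorem~\ref{thm:main} from a general online selection theorem
(Theorem~\ref{thm:select}), which is our main technical contribution. Its
bounds depend only polynomially on the size of the conflicts, whereas
\cite{DP,GJKKL} treat this size as a constant.

\paragraph{Techniques overview.} Our algorithm has a one-line description.

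\begin{mdframed}[hidealllines=true,backgroundcolor=gray!15]
Choose among the options that are still valid, giving each a weight equal to
the reciprocal of its chance of having survived, as measured along the actual
execution.
\end{mdframed}

Scaling by survival probabilities that depend on the execution is the device
that \cite{BSVW24} introduced for online matching. There, an edge can be lost
in only two ways, one for each endpoint. With conflicts, whether a decision
endangers an option depends on combinations of many earlier decisions. To
control the weights we therefore need to know the \emph{joint} law of those
decisions, and that law depends on the weights.

We resolve this circularity with two implications. First, if the weights are
bounded and different constraints are rarely endangered by the same decision,
then a product of many weights is almost a supermartingale. As a consequence,
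when each step offers $q$ options, any small set $S$ of options is chosen with
probability at most $2((1+\eps)/q)^{|S|}$. Second, this bound is precise
enough to show, through high moments, that the weights are bounded and that
shared dangers are rare. A stopping time joins the two implications. No
differential equations, reserve colors or completion phase are needed.

\paragraph{Secondary Results and Extensions.}
The reduction from list coloring to matching in \cite{DP} can be carried out
online, which gives the following.

\begin{corollary}\label{cor:list}
For all $r,g\ge2$ and $\delta\in(0,1)$ there are $\theta,C>0$ with the
following property. Let $(G,H)$ be $(D,\delta,\theta)$-sparse, where $G$ has
$n\ge3$ vertices and maximum degree at most $D$, and $D\ge(\ln n)^C$. Suppose
that the edges arrive online with lists of at least $(1+D^{-\theta})D$ colors.
Then with high probability they can be colored online from their lists so that
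every color class is a conflict-free matching.
\end{corollary}

One special case is an online form of a theorem of Frieze and Mubayi
\cite{FM}. For fixed $j\ge3$, the vertices of a linear $j$-uniform hypergraph
of maximum degree $\Delta\ge(\ln n)^{C_j}$ can be colored online with
$O((\Delta/\ln\Delta)^{1/(j-1)})$ colors and no monochromatic edge.

Our second application has conflicts of unbounded size. An edge coloring is
\emph{acyclic} if it is proper and no cycle has only two colors. Fiam\v{c}\'ik
\cite{Fia} and Alon, Sudakov and Zaks \cite{ASZ} conjectured that $\Delta+2$
colors always suffice. The latest offline bound for all graphs that we know of
is $\lceil3.142(\Delta-1)\rceil+1$, due to Kirousis, Livieratos and Singh
\cite{KLS}. Online, a greedy distance-two coloring uses $O(\Delta^2)$ colors,
and we know of no better published guarantee. We obtain the optimal leading
term.

\begin{theorem}\label{thm:acyclic}
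There is a constant $C$ with the following property. Suppose that the edges of
a simple graph with $n\ge3$ vertices and maximum degree $\Delta\ge(\ln n)^C$
arrive in an order fixed in advance, each with a list of at least
$\Delta+100\Delta/\ln\Delta$ colors. Then a randomized online algorithm finds
an acyclic edge coloring from these lists with probability at least
$1-n^{-10}$.
\end{theorem}

If all lists are equal, pairing up the colors decomposes the graph online into
$(1/2+o(1))\Delta$ linear forests, which is also asymptotically optimal. We do
not optimize $C$, we make no claim about adaptive adversaries, and
Theorem~\ref{thm:acyclic} does not settle the $\Delta+2$ conjecture.

\subsection{Related Work}

For online edge coloring, the $(1+o(1))\Delta$ bound of \cite{BSVW24} holds
for $\Delta=\omega(\log n)$ and extends to lists. The same authors later
determined the degree thresholds for deterministic and for randomized
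algorithms \cite{BSVW25}. We follow \cite{BSVW25} in sampling a color directly
from a vector of weights and tracking the total of that vector.

Reweighting colors so as to preserve their expectations goes back to Johansson
\cite{Joh}. Versions that process one vertex at a time were used for sparse
degenerate graphs and hypergraphs by Martinsson \cite{Mar}, by Brada\v{c},
Fox, Steiner, Sudakov and Zhang \cite{BFSSZ}, and by Dhawan \cite{Dha}. Those
works aim at the right order of magnitude, while we must also use matching
constraints up to a $1-o(1)$ fraction of their capacity. Our moment estimates
follow the upper-tail method of Janson, Oleszkiewicz and Ruci\'nski \cite{JOR}
and the disjointness argument of Erd\H{o}s and Tetali \cite{ET}. Forbidding
pairs of edges that share too many conflicts is an idea from \cite{GJKKL}.

Linear bounds for offline acyclic edge coloring begin with Alon, McDiarmid and
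Reed \cite{AMR}; see also \cite{EP}. Cai, Perarnau, Reed and Watts \cite{CPRW}
proved that $(1+\eps)\Delta$ colors suffice when the degree and the girth are
large.

\section{Preliminaries}

\paragraph{Problem definition and notation.}
In the \emph{online selection problem}, requests $1,\dots,m$ arrive in this
order. Request $e$ has a set $O_e$ of exactly $q$ \emph{options}. These sets
are disjoint, and $e(\alpha)$ denotes the request of option $\alpha$. There
are two kinds of constraints. A \emph{resource} is a named set of options. A
\emph{conflict} is a set of between $2$ and $\ell$ options from distinct
requests. A set of options is \emph{valid} if it has at most one option from
each request, has at most one option from each resource, and contains no
conflict. The goal is to choose one option per request so that the chosen set
is valid.

When request $e$ arrives, the algorithm learns $O_e$, the resources that
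contain each option of $O_e$, and the conflicts whose latest option is in
$O_e$. Throughout the paper the input is fixed before the algorithm starts,
and the numerical parameters (such as $D$, $N$, $\Delta$ and $n$) are known.

A \emph{pattern} of $\alpha$ is a set $F\setminus\{\alpha\}$, where $F$ is a
conflict whose latest option is $\alpha$. We write $\cP(\alpha)$ for the
family of these patterns. The latest option of a pattern $P$ is $\tp(P)$, and
$P^\circ=P\setminus\{\tp(P)\}$ is its \emph{stem}.

Some conflicts of size two may be designated as \emph{marked}. (Marks are
needed only for Theorem~\ref{thm:main}.) Two distinct options are \emph{close}
if they share a request, share a resource, or form a marked conflict. The set
$\cl(\gamma)$ consists of $\gamma$ and the options close to it. A set is
\emph{scattered} if no two of its members are close. Every valid set is
scattered.

\paragraph{Probabilistic tools.} We use one martingale inequality and one
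counting fact.

\begin{lemma}[Freedman \cite{Fre}]\label{lem:freedman}
Let $X_1,\dots,X_m$ be martingale differences with $|X_s|\le J$, whose
conditional variances always sum to at most $V$. Then for $\lambda>0$,
\[
\Pr\Big[\sum_s X_s\ge\lambda\Big]\le
\exp\Big(-\frac{\lambda^2}{2(V+J\lambda/3)}\Big).
\]
\end{lemma}

\begin{fact}\label{fact:tuples}
Let $(\xi_i)$ be nonnegative numbers, and let \emph{touching} be a symmetric
and reflexive relation on their indices. Suppose that the indices touching any
one index have total $\xi$-mass at most $\zeta$, and that
$\sum_i\xi_i\ge k\zeta$. Then the sum of $\xi_{i_1}\cdots\xi_{i_k}$ over the
ordered $k$-tuples of pairwise non-touching indices is at least
$(\sum_i\xi_i-k\zeta)^k$.
\end{fact}

\begin{proof}
Choose the indices one at a time. The earlier choices always exclude mass at
most $k\zeta$.
\end{proof}

\section{Online Selection Algorithm}

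\subsection{The Algorithm}

The simplest rule would choose a uniformly random valid option. This favors
options that tend to survive, and an adversarial order can make such options
crowd into the same resources. We instead aim to choose every option with
probability about $1/q$.

A \emph{guard} is a resource or an option. The guards of option $\alpha$ form
the set $\Phi(\alpha)$, which consists of $\alpha$ itself and the resources
that contain $\alpha$. The guard $\alpha$ keeps track of the patterns of
$\alpha$. Let $\beta_s$ be the option chosen at step $s$, and let
$\sigma_s=\{\beta_1,\dots,\beta_s\}$. The \emph{threats} at step $s$ to a
resource $R$ and to an option $\alpha$ are
\[
K_s(R)=R\cap O_s,\qquad
K_s(\alpha)=\{\tp(P): P\in\cP(\alpha),\ \tp(P)\in O_s,\
P^\circ\subseteq\sigma_{s-1}\}.
\]

\begin{mdframed}[hidealllines=true,backgroundcolor=gray!15]
\begin{algorithm}[\textsc{SurvivalWeightedSelection}]\label{alg}
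Set $Z_0(\phi)=1$ for every guard $\phi$, and write
$W_s(\alpha)=\prod_{\phi\in\Phi(\alpha)}Z_s(\phi)$. When request $s$ arrives:
\begin{itemize}[nosep]
\item Compute $Q_s=\sum_{\beta\in O_s}W_{s-1}(\beta)$, and abort if $Q_s=0$.
\item Choose $\beta_s\in O_s$ according to the distribution
$p_s(\beta)=W_{s-1}(\beta)/Q_s$.
\item For every guard $\phi$, let $h_s(\phi)=p_s(K_s(\phi))$ and set
\[
Z_s(\phi)=\begin{cases}0&\text{if }\beta_s\in K_s(\phi),\\
Z_{s-1}(\phi)/(1-h_s(\phi))&\text{otherwise.}\end{cases}
\]
\end{itemize}
\end{algorithm}
\end{mdframed}

The division is legitimate, since $\beta_s\notin K_s(\phi)$ implies
$h_s(\phi)\le1-p_s(\beta_s)<1$. An option $\beta\in O_s$ has positive weight
exactly when $\sigma_{s-1}\cup\{\beta\}$ is valid, so $\sigma_s$ is always
valid.

Although the last line mentions guards that have not yet been revealed, the
algorithm is online. The value $W_{s-1}(\beta)$ for $\beta\in O_s$ is needed
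only at step $s$. At that time it can be computed from the guards of $\beta$
by replaying the stored distributions $p_1,\dots,p_{s-1}$.

\subsection{The Guarantee}

Fix integers $r\ge1$ and $\ell\ge2$, reals $\eps\in(0,1/10]$ and
$\Gamma,\kappa\ge1$, and an upper bound $N\ge3$ on the total number of options
and resources. Define
\[
y=\frac{1+\eps}{q},\qquad M=\eps^{-r}e^{3\Gamma},\qquad
k=\Big\lceil\frac{20\ln N}{\eps}\Big\rceil,\qquad t=2k\ell.
\]
For sets of options $U$ and $X$, let $w_U(X)=y^{|X\setminus U|}$ if $X\cup U$
is scattered, and let $w_U(X)=0$ otherwise. A family $\cW$ of sets, with
repetitions allowed, is \emph{light} if
\[
\sum_{X\in\cW}w_U(X)\le\kappa\qquad\text{for every $U$ with }|U|\le t.
\]
Informally, if options were chosen independently with probability $y$, then
few members of a light family would be chosen, even after $U$ is planted.

\begin{theorem}\label{thm:select}
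Suppose that $q\ge100(r+1)^2t^2\kappa M^3$ and that the following hold.
\begin{enumerate}[label=(A\arabic*),nosep]
\item Every option lies in at most $r$ resources, and every resource has size
at most $(1-3\eps)q$.
\item Every pattern is scattered, and
$\sum_{P\in\cP(\alpha)}y^{|P|}\le\Gamma$ for every option $\alpha$.
\item A resource shares at most $\kappa$ options with any other resource and
with any request. Every option lies in at most $\kappa$ marked conflicts.
\item The following families are light, for all options
$\alpha,\beta,\gamma$, all requests $e$, and all options $\alpha'$ such that
$e(\alpha')\ne e(\alpha)$ and $\{\alpha,\alpha'\}$ is not marked:
\begin{align*}
\cW_1(\alpha,\gamma)&=\big(P^\circ: P\in\cP(\alpha),\
 P\cap\cl(\gamma)\ne\emptyset\big),\\
\cW_2(\alpha,\alpha')&=\big(P^\circ\cup P'^\circ: P\in\cP(\alpha),\
 P'\in\cP(\alpha'),\ \tp(P)=\tp(P')\big),\\
\cW_3(e,\beta)&=\big(P^\circ: \alpha\in O_e,\ P\in\cP(\alpha),\
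 \tp(P)=\beta\big).
\end{align*}
\end{enumerate}
Then there is an event $\mathcal G$ of probability at least $1-N^{-5}$ on
which Algorithm~\ref{alg} serves every request. Moreover,
$\Pr[\mathcal G\text{ and }S\subseteq\sigma_m]\le2y^{|S|}$ for every set $S$
of at most $t$ options.
\end{theorem}

\paragraph{Analysis: Intuition and Overview.}
Each $Z_s(\phi)$ has conditional mean $Z_{s-1}(\phi)$ as long as
$h_s(\phi)<1$. A product of such factors can drift upward only when one option
threatens two of the guards. The families $\cW_1$ and $\cW_2$ count these
coincidences. The family $\cW_3$ counts how many options of a single request
one choice can destroy, and so it bounds the downward jumps of that request's
total weight. Section~\ref{sec:product} bounds the drift of products up to a
stopping time. Section~\ref{sec:nostop} uses this bound to show that the
stopping time is unlikely to be reached.

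\section{Analysis of the Online Selection Algorithm}

Call step $s$ \emph{good} if:
\begin{enumerate}[label=(G\arabic*),nosep]
\item every family in (A4) has at most $2\kappa$ members contained in
$\sigma_{s-1}$;
\item $Z_{s-1}(R)\le1/\eps$ for every resource $R$, and
$Z_{s-1}(\alpha)\le e^{3\Gamma}$ for every option $\alpha$;
\item $Q_s\ge(1-\eps/4)q$.
\end{enumerate}
Let $\tau$ be the first step that is not good, with $\tau=m+1$ if all steps
are good. The event $\{s<\tau\}$ is determined by $\sigma_{s-1}$, and the
algorithm does not abort before step $\tau$. Put $\sigma^*=\sigma_{\tau-1}$
and $p^*(\beta)=p_{e(\beta)}(\beta)\,\one[e(\beta)<\tau]$.

\paragraph{Choice of parameters.} Let $t'=(r+1)t$ and $\eta=4\kappa M/q$. The
hypotheses give
\begin{equation}\label{eq:par}
\eta\le\frac1{25\,t'^2M^2},\qquad M\ge20,\qquad \eps t\ge80\ln N.
\end{equation}
Every smallness condition on $\eta$ used below follows from \eqref{eq:par}.

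\subsection{Products of Weights}\label{sec:product}

\begin{observation}\label{obs:good}
The following hold in every execution.
\begin{enumerate}[label=(\roman*),nosep]
\item If $s<\tau$, then $W_{s-1}(\alpha)\le M$ for all $\alpha$, and
$p_s(\beta)\le yW_{s-1}(\beta)\le yM\le\eta/(2\kappa)$ for all
$\beta\in O_s$.
\item If $s<\tau$, then $h_s(\phi)\le\eta$ for every guard $\phi$.
\item Let $\phi\ne\psi$ be guards. If both are options, assume that they
belong to distinct requests and do not form a marked conflict. Then
$\sum_{s<\tau}p_s(K_s(\phi)\cap K_s(\psi))\le\eta$.
\end{enumerate}
\end{observation}

\begin{proof}
Part (i) follows from (G2), (G3) and $1/(1-\eps/4)\le1+\eps\le2$. By (i), the
other two parts only require that at most $2\kappa$ options contribute.

For (ii), use (A3) if $\phi$ is a resource. If $\phi$ is an option, apply (G1)
to $\cW_1(\phi,\gamma)$ with $\gamma\in O_s$.

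For (iii), use (A3) if both guards are resources. Otherwise, each common
threat at a step $s<\tau$ is witnessed by stems contained in
$\sigma_{s-1}\subseteq\sigma_{\tau-2}$, so we may apply (G1) at the good step
$\tau-1$. For an option $\alpha$ and a nonempty resource $R$, apply it to
$\cW_1(\alpha,\gamma)$ with $\gamma\in R$. For two options, apply it to
$\cW_2$.
\end{proof}

The next lemma is the core of the analysis.

\begin{lemma}[Product bound]\label{lem:product}
Let $T$ be a set of at most $t$ options from distinct requests, containing no
marked conflict, and let $S\subseteq T$. For $\beta\in T$, let
$\Phi_\beta\subseteq\Phi(\beta)$ be pairwise disjoint sets, and put
$V_\beta=\prod_{\phi\in\Phi_\beta}Z_{e(\beta)-1}(\phi)$. For $\beta\in S$, let
$I_\beta=1/p_{e(\beta)}(\beta)$ if $\beta$ is chosen, and $I_\beta=0$
otherwise. Then
\[
\E\Big[\one[e(\beta)<\tau\text{ for all }\beta\in T]\,
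\prod_{\beta\in T}V_\beta\prod_{\beta\in S}I_\beta\Big]\le2 .
\]
\end{lemma}

\begin{proof}
For $0\le s<\tau$ define
\[
X_s=\prod_{\beta\in T}\prod_{\phi\in\Phi_\beta}Z_{\min\{s,e(\beta)-1\}}(\phi)
\cdot\prod_{\beta\in S:\ e(\beta)\le s}I_\beta .
\]
Condition on $\sigma_{s-1}$, where $1\le s<\tau$. Let $\Psi$ be the union of
the sets $\Phi_\beta$ with $e(\beta)>s$, so that $|\Psi|\le t'$. Put
\[
\bar h=\sum_{\phi\in\Psi}h_s(\phi)\le t'\eta\le\frac12,\qquad
b_s=\sum_{\{\phi,\psi\}\subseteq\Psi,\ \phi\neq\psi}
p_s(K_s(\phi)\cap K_s(\psi)).
\]
At step $s$, the guards in $\Psi$ multiply $X_{s-1}$ by
\[
\frac{\one[\beta_s\notin\bigcup_{\phi\in\Psi}K_s(\phi)]}
{\prod_{\phi\in\Psi}(1-h_s(\phi))},
\]
and the denominator is at least $1-\bar h$.

If $S$ has no option in $O_s$, this is the only change. By Bonferroni's
inequality its mean is at most $(1-\bar h+b_s)/(1-\bar h)\le1+2b_s$, and we
set $c_s=2b_s$. If $\beta\in S\cap O_s$, there is an additional factor
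$I_\beta$, of mean at most $1$. The mean of the whole multiplier is then at
most $1/(1-\bar h)\le1+2t'\eta$, and we set $c_s=2t'\eta$.

In both cases $c_s$ is determined by $\sigma_{s-1}$. Hence
$X_s\exp(-\sum_{j\le s}c_j)$, stopped at $s=\tau-1$, is a nonnegative
supermartingale that starts at $1$. By Observation~\ref{obs:good}(iii),
\[
\sum_{s<\tau}c_s\le t'^2\eta+2tt'\eta\le\ln2 .
\]
Thus $\E[X_{\tau-1}]\le2$. On the event in the statement, $X_{\tau-1}$ equals
the product there.
\end{proof}

\begin{corollary}\label{cor:spread}
If $S$ and $S'$ are disjoint, $S\cup S'$ is scattered, and $|S|+|S'|\le t$,
then
\[
\E\Big[\one[S\subseteq\sigma^*]\prod_{\beta\in S'}p^*(\beta)\Big]
\le2y^{|S|+|S'|}.
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:product} with $T=S\cup S'$ and
$\Phi_\beta=\Phi(\beta)$. These sets of guards are disjoint because $T$ is
scattered. If $e(\beta)<\tau$, then Observation~\ref{obs:good}(i) gives
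$p^*(\beta)\le yV_\beta$ and $\one[\beta\in\sigma^*]\le yV_\beta I_\beta$.
\end{proof}

A set that is not scattered is never contained in $\sigma^*$. Therefore
$\Pr[S\subseteq\sigma^*]\le2w_\emptyset(S)$ whenever $|S|\le t$.

\subsection{Every Step Is Good}\label{sec:nostop}

We bound the probability of each way in which step $\tau$ can fail to be good.

\begin{lemma}[Shared threats]\label{lem:g1}
A fixed family $\cW$ from (A4) has more than $2\kappa$ members contained in
$\sigma^*$ with probability at most $2^{1-k}$.
\end{lemma}

\begin{proof}
Let $\nu$ be the number of such members. Members of $\cW$ have size at most
$2\ell$, so a union of $k$ of them has size at most $t$. Consequently
\[
\E[\nu^k]\le2\sum_{X_1,\dots,X_k\in\cW}w_\emptyset(X_1\cup\dots\cup X_k)
=2\sum_{X_1,\dots,X_k\in\cW}\ \prod_{i=1}^k
w_{X_1\cup\dots\cup X_{i-1}}(X_i)\le2\kappa^k .
\]
The last step sums over $X_k,X_{k-1},\dots,X_1$ in turn and uses lightness.
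Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}[Option guards]\label{lem:g2a}
For every option $\alpha$, $\Pr[Z_{\tau-1}(\alpha)>e^{3\Gamma}]\le2^{1-k}$.
\end{lemma}

\begin{proof}
For $P\in\cP(\alpha)$, let
$\xi_P=\one[P^\circ\subseteq\sigma^*]\,p^*(\tp(P))$. Suppose that
$Z_{\tau-1}(\alpha)>e^{3\Gamma}$. Since $-\ln(1-h)\le1.1h$ for
$0\le h\le\eta$, we get
\[
\sum_P\xi_P\ge\sum_{s<\tau}h_s(\alpha)>2.5\,\Gamma .
\]
Say that $P'$ touches $P$ if $P'$ meets $\cl(\gamma)$ for some $\gamma\in P$.
If $\xi_{P'}>0$, then $P'^\circ\subseteq\sigma_{\tau-2}$. By (G1) at step
$\tau-1$, at most $2\kappa\ell$ such patterns touch a given $P$, and their
total mass is at most $\ell\eta$.

Let $\Xi$ be the sum of $\xi_{P_1}\cdots\xi_{P_k}$ over the pairwise
non-touching $k$-tuples. On the event under consideration,
Fact~\ref{fact:tuples} gives
$\Xi\ge(2.5\Gamma-k\ell\eta)^k\ge(2\Gamma)^k$. On the other hand, the patterns
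in such a tuple are disjoint and have a scattered union. Apply
Corollary~\ref{cor:spread}, with $S$ the union of their stems and $S'$ the set
of their tops. This gives $\E[\Xi]\le2(\sum_Py^{|P|})^k\le2\Gamma^k$, and
Markov's inequality applies.
\end{proof}

Resources need a finer argument, because they may be nearly full. We use the
telescoping identity that \cite{BSVW24} uses for the probability that a vertex
is free.

\begin{lemma}[Resource guards]\label{lem:g2b}
For every resource $R$, $\Pr[Z_{\tau-1}(R)>1/\eps]\le2N^{-10}$.
\end{lemma}

\begin{proof}
For $\beta\in R$, let $\Phi_\beta=\Phi(\beta)\setminus\{R\}$, let $V_\beta$ be
as in Lemma~\ref{lem:product}, and let
$\xi_\beta=yV_\beta\one[e(\beta)<\tau]$. By (G2),
$\xi_\beta\le yM\le\eta/(2\kappa)$.

Suppose that $Z_{\tau-1}(R)>1/\eps$. Then $Z_s(R)>0$ for all $s<\tau$, and for
$1\le s<\tau$,
\[
\frac1{Z_{s-1}(R)}-\frac1{Z_s(R)}=\frac{h_s(R)}{Z_{s-1}(R)}
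=\sum_{\beta\in R\cap O_s}\frac{V_\beta}{Q_s}
\le\sum_{\beta\in R\cap O_s}\xi_\beta .
\]
Summing over $s$ gives $\sum_{\beta\in R}\xi_\beta>1-\eps$.

Say that two options of $R$ touch if they share a request, share a resource
other than $R$, or form a marked conflict. By (A3), each option touches at
most $(r+1)\kappa$ options of $R$, of total mass at most $(r+1)\eta$. Define
$\Xi$ as in the previous proof. Since $k(r+1)\eta\le\eps/2$,
Fact~\ref{fact:tuples} gives $\Xi\ge(1-3\eps/2)^k$ on our event.

For a pairwise non-touching tuple, the sets $\Phi_\beta$ are disjoint. So
Lemma~\ref{lem:product} with $S=\emptyset$ gives
$\E[\Xi]\le2(y|R|)^k\le2(1-2\eps)^k$. By Markov's inequality, the event has
probability at most $2(1-\eps/2)^k\le2N^{-10}$.
\end{proof}

\begin{lemma}[Total weight]\label{lem:g3}
For every request $e$,
$\Pr[\tau=e\text{ and }Q_e<(1-\eps/4)q]\le N^{-10}$.
\end{lemma}

\begin{proof}
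Throughout this proof, $s$ ranges over the steps with $s<\min\{e,\tau\}$, and
$\alpha$ ranges over $O_e$. Let $Y_s=\sum_\alpha W_s(\alpha)$, so that $Y_0=q$
and $Y_{e-1}=Q_e$. Put
\[
\bar h_s(\alpha)=\sum_{\phi\in\Phi(\alpha)}h_s(\phi)\le(r+1)\eta,\qquad
a_s(\alpha)=\prod_{\phi\in\Phi(\alpha)}\frac1{1-h_s(\phi)} .
\]
Then $e^{\bar h_s(\alpha)}\le a_s(\alpha)\le1+2\bar h_s(\alpha)\le2$. Say that
$\beta_s$ \emph{hits} $\alpha$ if it threatens a guard of $\alpha$, and define
\[
L_s=\sum_\alpha W_{s-1}(\alpha)a_s(\alpha)\one[\beta_s\text{ hits }\alpha],
\qquad \Lambda_s=\sum_\alpha W_{s-1}(\alpha)\bar h_s(\alpha),\qquad
\mu_s=\E[L_s\mid\sigma_{s-1}].
\]
By the update rule and a union bound over the guards of $\alpha$,
\begin{equation}\label{eq:drift}
Y_s-Y_{s-1}\ge\Lambda_s-L_s,\qquad \mu_s\le(1+2(r+1)\eta)\Lambda_s .
\end{equation}

\emph{Step size.} The option $\beta_s$ hits at most $r\kappa$ options of $O_e$
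through resources, by (A3). It hits at most $2\kappa$ through their own
guards, by (G1) for $\cW_3(e,\beta_s)$. Hence $0\le L_s\le J$, where
$J=2(r+2)\kappa M$.

\emph{Variance.} Fix $\alpha$, and let $s'$ be the last step in our range with
$W_{s'-1}(\alpha)>0$. Then
$\sum_{s<s'}\bar h_s(\alpha)\le\ln W_{s'-1}(\alpha)\le\ln M$, and
$\bar h_{s'}(\alpha)\le1$. It follows that
\[
\sum_s\Lambda_s\le qM(\ln M+1)\le qM^2 .
\]
The conditional variance of $L_s$ is at most $J\mu_s$, so these variances sum
to at most $2JqM^2$.

\emph{Conclusion.} By \eqref{eq:drift} and \eqref{eq:par},
$\sum_s(\mu_s-\Lambda_s)\le2(r+1)\eta qM^2\le\eps q/8$. The event in the
statement implies $\sum_s(L_s-\Lambda_s)>\eps q/4$, and therefore
$\sum_s(L_s-\mu_s)>\eps q/8$. Apply Lemma~\ref{lem:freedman} to the
differences $L_s-\mu_s$, taken to be zero outside our range. The probability
is at most
\[
\exp\Big(-\frac{\eps^2q}{384JM^2}\Big)
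=\exp\Big(-\frac{\eps^2q}{768(r+2)\kappa M^3}\Big)
\le e^{-(\eps t)^2/8}\le N^{-10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
Let $\mathcal G=\{\tau=m+1\}$. If $\mathcal G$ fails, then one of the events
in Lemmas~\ref{lem:g1}--\ref{lem:g3} occurs. There are at most $3N^2$ families
in (A4), at most $N$ guards, and at most $N$ requests. Since
$2^{-k}\le N^{-100}$, a union bound gives $\Pr[\mathcal G]\ge1-N^{-5}$. On
$\mathcal G$ we have $\sigma^*=\sigma_m$, so the last claim follows from
Corollary~\ref{cor:spread}.
\end{proof}

\subsection{From Selection to Conflict-Free Matching}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take $\theta\le1/g$ small and then $C$ large, which forces $D$ to be large.
We may assume that $A\neq\emptyset$, so $D\le N$.

The requests are the vertices of $A$. Each keeps
$q=\lceil(1+D^{-\theta})D\rceil\le3D$ of its edges as options, and conflicts
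that use a discarded edge are dropped. Each vertex of $B$ defines a resource.
With $\ell=g$ and $\eps=D^{-\theta}/10$, condition (A1) holds and $y\le1/D$.
We use $1/D$ in place of $y$ in all upper bounds below. We write $X\lesssim Y$
if $X\le c\,(t\ln D)^cY$ for some $c=c(r,g)$.

\emph{Marking twins.} Let $\cP_0(\alpha)$ be the family of patterns of
$\alpha$ that come from $H$. By (S2),
$\sum_{P\in\cP_0(\alpha)}D^{-|P|}\le g\theta\ln D$. Call options
$\alpha,\alpha'$ of distinct requests \emph{twins} if
\[
\sum_{P\in\cP_0(\alpha)\cap\cP_0(\alpha'),\ |P|\ge2}D^{-|P|}>D^{-\delta/2}.
\]
By (S3), a set of size at least two is a pattern of at most $D^{1-\delta}$
options. Hence an option has at most $\lambda:=D^{1-\delta/2}\ln D$ twins.

Make every pair of twins a marked conflict. Then delete each conflict whose
pattern contains a marked pair; such a conflict is redundant. Both operations
can be done online, since whether two options are twins is known once both
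have arrived. The members of $H$ are matchings, so all remaining patterns are
scattered. Thus (A2) holds with $\Gamma=g\theta\ln D+1$. By (S1), condition
(A3) holds for any $\kappa\ge\lambda$.

\emph{Two estimates.} Let $T$ be a set of at least two options, and let
$|U|\le t+g$. Group the conflicts $F\supseteq T$ according to
$F\cap(T\cup U)$. There are at most $(|U|+1)^g$ groups, so (S3) gives
\begin{equation}\label{eq:codeg}
\sum_{F\supseteq T,\ F\not\subseteq T\cup U}D^{-|F\setminus(T\cup U)|}
\lesssim D^{-\delta},\qquad
|\{F:T\subseteq F\subseteq T\cup U\}|\lesssim1 .
\end{equation}
Apply this with $T=\{\alpha,\gamma\}$ for each $\gamma\in U\setminus\{\alpha\}$,
and use $|P^\circ\setminus U|\ge|P\setminus U|-1$. We obtain
\begin{equation}\label{eq:meet}
\sum_{P\in\cP(\alpha),\ P^\circ\cap U\ne\emptyset}D^{-|P^\circ\setminus U|}
\lesssim D^{1-\delta}.
\end{equation}
Now fix $U$ with $|U|\le t$. We show that each family in (A4) has total weight
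$\lesssim D^{1-\delta/2}$.

\emph{The family $\cW_1(\alpha,\gamma)$.} By \eqref{eq:meet}, we need only
consider patterns whose stems avoid $U$. Such a pattern has weight at most
$D^{1-|P|}$. We have $|\cl(\gamma)|\lesssim D$. For each
$\gamma'\in\cl(\gamma)$, the patterns of size at least two that contain
$\gamma'$ have total weight at most $gD^{-\delta}$, by (S3).

For a pattern $\{\gamma'\}$ of size one there are three possibilities: the
pair $\{\alpha,\gamma'\}$ is marked, the pair $\{\gamma,\gamma'\}$ is marked,
or $\{\alpha,\gamma'\}\in H$ and $\gamma'$ contains a vertex of $\gamma$. In
the last case that vertex is not in $\alpha$. By (S4), there are at most
$2\lambda+rD^{1-\delta}$ such patterns.

\emph{The family $\cW_3(e,\beta)$.} For each of the $q$ options
$\alpha\in O_e$, the stems not contained in $U$ contribute
$\lesssim D^{-\delta}$, by \eqref{eq:codeg} with $T=\{\alpha,\beta\}$. There
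are $\lesssim1$ possible stems $P^\circ\subseteq U$. For each of them, at most
$D^{1-\delta}+\lambda$ options $\alpha\in O_e$ make
$P^\circ\cup\{\beta,\alpha\}$ a conflict. This follows from (S3) if
$P^\circ\ne\emptyset$, and from (S4) and the bound on twins otherwise.

\emph{The family $\cW_2(\alpha,\alpha')$.} For fixed $P$, apply
\eqref{eq:codeg} with $T=\{\alpha',\tp(P)\}$ and with $U\cup P^\circ$ in place
of $U$. It shows that the sum of $D^{-|P'^\circ\setminus(U\cup P^\circ)|}$
over $P'$ is $\lesssim1$. By \eqref{eq:meet} and symmetry, the pairs in which
either stem meets $U$ contribute $\lesssim D^{1-\delta}$.

Every other pair has weight at most $D^{-|P^\circ\cup P'^\circ|}$. We have
$\sum_PD^{-|P^\circ|}\le\Gamma D$. For fixed $P$, the sum of
$D^{-|P'^\circ\setminus P^\circ|}$ over $P'\not\subseteq P$ is
$\lesssim D^{-\delta}$, by \eqref{eq:codeg} with $P^\circ$ in place of $U$. By
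symmetry, the pairs with $P\ne P'$ therefore contribute
$\lesssim D^{1-\delta}$. The pairs with $P=P'$ and $|P|\ge2$ contribute at
most $D^{1-\delta/2}$, because $\alpha$ and $\alpha'$ are not twins. Those
with $P=P'$ and $|P|=1$ contribute at most $D^{1-\delta}+2\lambda$, by (S4).

\emph{Conclusion.} Conditions (A1)--(A4) hold with
$\kappa\lesssim D^{1-\delta/2}$. Also $t=O(D^\theta\ln N)$ and
$M=O(D^{(r+3g)\theta})$. Hence, for some $c'=c'(r,g)$,
\[
100(r+1)^2t^2\kappa M^3\le c'(\ln N)^{c'}D^{1-\delta/2+c'\theta}.
\]
This is at most $D\le q$ if $\theta\le\delta/(4c')$ and $C$ is large enough.
Theorem~\ref{thm:select} now applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
Shorten each list to $\lceil(1+D^{-\theta})D\rceil$ colors. As in \cite{DP},
let $A=E(G)$, and let $B$ consist of vertex--color pairs. For each edge $f$
and each color $c$ in its list, create the edge
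$\{f\}\cup\{(v,c):v\in f\}$. The new conflicts are the monochromatic copies of
members of $H$. This instance is revealed online, has edges of size at most
$r+1$, has degrees at most $D$ in $B$, and inherits (S1)--(S4). It has
$O(nD^2)$ vertices and edges. Apply Theorem~\ref{thm:main}, enlarging $C$ if
necessary.
\end{proof}

For the statement on linear $j$-uniform hypergraphs, let $G$ consist of
disjoint singleton edges, one for each vertex to be colored, and let $H$ be
the given hypergraph. Take $\delta=1/2$ and
$D=K(\Delta/\ln\Delta)^{1/(j-1)}$ for a large constant $K$. Then (S2) holds by
the choice of $D$, (S3) holds by linearity, and (S1) and (S4) are vacuous.

\appendix
\section{Online Acyclic Edge Coloring}

In this appendix we prove Theorem~\ref{thm:acyclic}. Taking $C$ large makes
$\Delta$ and $n$ as large as we need. Set
\[
\eps=\frac{20}{\ln\Delta},\qquad
q=\Big\lceil\frac{\Delta}{1-3\eps}\Big\rceil\le\Delta+\frac{100\Delta}{\ln\Delta},
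\qquad \ell=\Big\lceil\frac{8\ln n}{\eps}\Big\rceil,\qquad N=n^4,\qquad r=2.
\]
Then $q\le2\Delta$, $y\Delta\le1-2\eps$ and $\ell\le t=O(\ln^4n)$.

The requests are the edges. The options of an edge $f$ are the pairs $(f,c)$
for $q$ colors $c$ from its list. For each vertex $v$ and color $c$, the
options of color $c$ on edges at $v$ form a resource (we omit empty ones). The
conflicts are the cycles of length at most $\ell$ that are colored alternately
with two colors. No conflict is marked, so a set is scattered exactly when it
is a proper partial coloring. Conditions (A1) and (A3) are immediate.

A pattern of $\alpha=(uv,c)$ is a path from $u$ to $v$ with $2j+1\ge3$ edges,
colored $a,c,a,\dots,c,a$. We call $a$ its \emph{partner color}. There are at
most $\Delta^{2j}$ underlying paths of this length, and each admits at most
$q$ partner colors. Therefore
\[
\sum_{P\in\cP(\alpha)}y^{|P|}\le qy\sum_{j\ge1}(y\Delta)^{2j}
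\le\frac{1+\eps}{2\eps}\le\frac1\eps ,
\]
and (A2) holds with $\Gamma=1/\eps$. It remains to verify (A4).

\subsection{Counting Alternating Paths}

From now on, $X\lesssim Y$ means $X\le t^{O(1)}Y$ with an absolute exponent.
Fix a scattered set $U$ with $|U|\le2t$. The \emph{weight} of a colored path
$X$ is $w_U(X)$. An \emph{$(a,c)$-path from $x$} is a path that starts at $x$,
has at most $\ell$ edges (possibly none), and is colored $a,c,a,\dots$. In
upper bounds we may ignore the lists and the arrival order.

\begin{lemma}\label{lem:paths}
Fix colors $a\ne c$ and vertices $x,z$. The $(a,c)$-paths from $x$ have total
weight $\lesssim1$. Those that end at $z$ and are not contained in $U$ have
total weight $\lesssim1/\Delta$.
\end{lemma}

\begin{proof}
Grow a path one edge at a time. If $U$ has an edge of the required color at
the current vertex, then only that edge can give nonzero weight, and it
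contributes a factor $1$. Otherwise there are at most $\Delta$ choices, each
contributing a factor $y$. As $y\Delta\le1$, the paths of any given length
have total weight at most $1$. This proves the first claim.

For the second claim, fix the length and the position of one edge outside $U$,
in at most $\ell^2$ ways. Grow the two remaining parts from $x$ and from $z$.
Since the graph is simple, their ends determine the selected edge, which
contributes a factor $y\le1/\Delta$.
\end{proof}

Deleting the top of a pattern $P$ of $(uv,c)$ leaves two \emph{arms}. They are
$(a,c)$-paths from $u$ and from $v$, where $a$ is the partner color. Given
$a$, the arms determine $P$.

Call a color \emph{old} if it appears in $U$ or in one of the options fixed in
the statement at hand, and \emph{new} otherwise. There are $\lesssim1$ old
colors. All new partner colors give a path the same weight, and each
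underlying path admits at most $q$ of them. So the sum over all new partner
colors is at most $q$ times the bound for a single new color.

\begin{lemma}\label{lem:arms}
Fix $\alpha=(uv,c)$. In each sum below, $P$ ranges over $\cP(\alpha)$.
\begin{enumerate}[label=(\roman*),nosep]
\item The sum of $w_U(P^\circ)$ over the patterns with a given partner color
is $\lesssim1$. The sum over all patterns is $\lesssim\Delta$.
\item For a vertex $z\notin\{u,v\}$, the sum of $w_U(P^\circ)$ over the
patterns through $z$ is $\lesssim1$.
\item For an option $\beta$, the sum of $w_U(P^\circ)$ over the patterns with
top $\beta$ and $P^\circ\not\subseteq U$ is $\lesssim1/\Delta$.
\item For an option $\beta$, there are $\lesssim1$ patterns with top $\beta$
and $P^\circ\subseteq U$. There are none unless $c$ appears in
$U\cup\{\beta\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply the first claim of Lemma~\ref{lem:paths} to both arms, and then sum
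over the partner color.

(ii) Old partner colors are covered by (i). Let the partner color be new. The
vertex $z$ lies on an arm. The part of that arm up to $z$ is nonempty and
begins with the new color, so it is not contained in $U$. By
Lemma~\ref{lem:paths}, this part contributes $\lesssim1/\Delta$, while the
rest of the arm and the other arm contribute $\lesssim1$. Multiply by $q$.

(iii) The arms end at the endpoints of $\beta$, in one of two orders, and at
least one arm is not contained in $U$. So each old partner color contributes
$\lesssim1/\Delta$. If the partner color is new, then $\beta$ has color $c$
and is not an end edge of $P$. Both arms then begin with an edge outside $U$,
so the new colors contribute $\lesssim q/\Delta^2$ in total.

(iv) The stem contains an end edge of $P$, so the partner color is old. Each
such stem has weight $1$, and (i) bounds their number. Finally, $P$ has an
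edge of color $c$, and $P\subseteq U\cup\{\beta\}$.
\end{proof}

\subsection{Conclusion of the Analysis}

\begin{lemma}\label{lem:light}
Condition (A4) holds with $\kappa=t^{O(1)}$.
\end{lemma}

\begin{proof}
Fix $U$ with $|U|\le t$. We may assume that $U$ is scattered, since otherwise
all weights vanish. Write $\alpha=(uv,c)$.

\emph{The family $\cW_1(\alpha,\gamma)$.} Let $\gamma=(zz',b)$. A pattern that
meets $\cl(\gamma)$ either uses the edge $zz'$, or has an edge of color $b$ at
$z$ or at $z'$. A pattern never uses the edge $uv$, and its edges of color $c$
avoid $u$ and $v$. Hence the pattern passes through a vertex of
$\{z,z'\}\setminus\{u,v\}$, or has partner color $b$. Apply
Lemma~\ref{lem:arms}(i) and (ii).

\emph{The family $\cW_3(e,\beta)$.} Sum the bounds of
Lemma~\ref{lem:arms}(iii) and (iv) over the $q$ options of $e$. In (iv), only
$\lesssim1$ of these options contribute.

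\emph{The family $\cW_2(\alpha,\alpha')$.} Let $\alpha'=(u'v',c')$, where
$u'v'\ne uv$. We have
\[
w_U(P^\circ\cup P'^\circ)=w_U(P^\circ)\,w_{U\cup P^\circ}(P'^\circ).
\]
For each $P$ of nonzero weight, apply Lemma~\ref{lem:arms} to $\alpha'$, with
$U\cup P^\circ$ in place of $U$ and with $\beta=\tp(P)$. By (iii) and (i), the
pairs with $P'^\circ\not\subseteq U\cup P^\circ$ contribute $\lesssim1$ in
total. By (iv), each $P$ belongs to $\lesssim1$ other pairs. It therefore
suffices to bound the sum of $w_U(P^\circ)$ over those $P$ for which some $P'$
with the same top satisfies $P'\subseteq U\cup P$.

Let $X$ consist of $u'$, $v'$ and the endpoints of the edges in $U$. We claim
that every such $P$ has an inner vertex in $X$, or has a partner color that
appears in $U\cup\{\alpha'\}$. Since $|X|\lesssim1$, the required bound then
follows from Lemma~\ref{lem:arms}(i) and (ii).

Suppose that no inner vertex of $P$ is in $X$, and let $a$ be the partner
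color of $P$. Let $I$ be the maximal subpath of $P'$ that contains the common
top and consists of options of $P$. Each end of $I$ is an end of $P'$ or is
incident to an option of $P'\setminus P\subseteq U$. So both ends of $I$ are
in $X$. As $I$ is also a subpath of $P$, its ends must be $u$ and $v$, and
thus $I=P$.

The paths $P$ and $P'$ have different pairs of ends, so $P$ is a proper
subpath of $P'$. In particular, the two colors of $P'$ are $a$ and $c$. If
$c'=a$, the claim holds. Otherwise both end edges of $P'$ have color $a$. One
of them lies outside $P$, and hence in $U$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
We have $M=\eps^{-2}e^{3/\eps}\le\Delta^{3/20}\ln^2\Delta$. By
Lemma~\ref{lem:light},
\[
100(r+1)^2t^2\kappa M^3\le\Delta^{9/20}(\ln n)^{O(1)},
\]
which is at most $q$ when $C$ is large. So Theorem~\ref{thm:select} applies.
On $\mathcal G$, the algorithm outputs a proper coloring with no two-colored
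cycle of length at most $\ell$.

A longer two-colored cycle would contain a two-colored path with $\ell$ edges.
There are at most $n\Delta^\ell q^2$ sets of options that form such a path. By
the last claim of Theorem~\ref{thm:select}, the probability that $\mathcal G$
holds and one of them is chosen is at most
\[
2nq^2(y\Delta)^\ell\le8n^3e^{-2\eps\ell}\le8n^{-13}.
\]
The total failure probability is at most $n^{-20}+8n^{-13}\le n^{-10}$.
\end{proof}

The algorithm does not need a list of all short cycles. It can compute each
set $K_s(\alpha)$ by following the two-colored paths of $\sigma_{s-1}$ from
the endpoints of $\alpha$. It therefore uses a polynomial number of arithmetic
operations and random samples.

\end{document}
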